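\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\prob}{{\mathbf P}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}

\begin{document}

\title{Noise Sensitivity and Locality for Bootstrap Percolation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Occupy the sites of $\{1,\ldots,L\}^3$ independently with probability $p$, and then repeatedly add any site that has three neighbours in the current set. We prove that the event that the whole cube is filled is noise sensitive at criticality, and likewise for the torus. This settles the three-dimensional case of a conjecture of Bartha and Pete. The main step is a locality theorem: with high probability, the cube is filled if and only if one of its subcubes of side $L^{o(1)}$ fills itself. It follows also that the filling probability is asymptotic to $1-e^{-\rho(p)L^3}$ for a suitable rate $\rho(p)$, and that the critical window has width at least $L^{-o(1)}$. All the results hold for the modified model as well.
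\end{abstract}

\section{Introduction}

Let each site of $\Z^3$ be {\bf occupied} independently with probability $p$. Write $A$ for the set of occupied sites and $\prob=\prob_p$ for its law. A set $W\subseteq\Z^3$ is {\bf closed} for the {\bf standard model} if no site outside $W$ has three or more neighbours in $W$. It is closed for the {\bf modified model} if no site outside $W$ has a neighbour in $W$ along each of the three axes. We fix either model, and write $\cl W$ for the smallest closed set containing $W$.

A box $\Lambda$ is {\bf internally spanned} if $\cl{A\cap\Lambda}=\Lambda$. Let $\cC_L$ be the event that $\{1,\ldots,L\}^3$ is internally spanned, and put
$$I(L)=I(L,p):=\prob_p(\cC_L).$$
Let $\cT_L$ be the event that the same occupied sites fill $\{1,\ldots,L\}^3$ when it is given the graph structure of a torus. Thus $\cC_L\subseteq\cT_L$. Throughout, $\cE_L$ stands for either $\cC_L$ or $\cT_L$. For $\epsilon\in(0,1)$, let $A^\epsilon$ be obtained from $A$ by resampling each site independently with probability $\epsilon$.

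\begin{thm}\label{noise}
Fix $\delta\in(0,1/2)$, let $p=p(L)$ satisfy $\delta\le\prob_p(\cE_L)\le1-\delta$, and let $\epsilon=\epsilon(L)$. As $L\to\infty$, the correlation between the events $\{A\in\cE_L\}$ and $\{A^\epsilon\in\cE_L\}$
\begin{enumerate}
\item tends to $0$ if $\displaystyle\frac{\epsilon\log L}{\log\log\log L}\to\infty$;
\item tends to $1$ if $\epsilon\le\exp\big(-(\log\log L)^{501}\big)$.
\end{enumerate}
\end{thm}

Theorem \ref{noise} rests on the following description of $\cE_L$. Given $\ell\le L$, divide $\{1,\ldots,\ell\lfloor L/\ell\rfloor\}^3$ into $\lfloor L/\ell\rfloor^3$ disjoint cubes of side $\ell$, called {\bf blocks}. Let $\cB_{L,\ell}$ be the event that some block is internally spanned.

\begin{thm}\label{local}
If $p$ is sufficiently small, then for all integers $\ell$ and $L$ with $\exp(p^{-500})\le\ell\le\exp(p^{-501})$ and $L\ge\ell^2$,
$$\prob\big(\cE_L\,\triangle\,\cB_{L,\ell}\big)\le 2\ell^{-1/4}\,\prob(\cB_{L,\ell}).$$
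\end{thm}

\begin{cor}\label{law}
\mbox{}
\begin{enumerate}
\item Let $\ell=\lceil\exp(p^{-500})\rceil$ and $\rho=\rho(p):=I(\ell,p)/\ell^3$. As $p\to0$, uniformly in $L\ge\ell^2$,
$$\prob_p(\cE_L)=(1+o(1))\big(1-e^{-\rho L^3}\big).$$
\item Fix $\delta\in(0,1/2)$. If $\prob_p(\cE_L)=\delta$ and $\prob_{p'}(\cE_L)=1-\delta$, and $L$ is sufficiently large, then
$p'-p\ge\exp\big(-(\log\log L)^{501}\big)$.
\end{enumerate}
\end{cor}

\subsubsection*{Remarks}

Noise sensitivity was introduced by Benjamini, Kalai and Schramm \cite{bks}. In answer to a question of Benjamini, Bartha and Pete \cite{bp} proved that two-neighbour bootstrap percolation on boxes and tori is noise sensitive in every dimension $d\ge2$. They conjectured the same for the $r$-neighbour rule whenever $3\le r\le d$ \cite[Conjecture 1.6]{bp}. They also identified the obstacle: for $r\ge3$, complete occupation was not known to be equivalent to the presence of a small seed. Theorem \ref{local} supplies this equivalence when $d=3$, and Theorem \ref{noise}(i) is a quantitative form of their conjecture in that dimension. To our knowledge no case of the conjecture was known. We do not prove it for $d\ge4$.

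The location of the transition is well understood. There is a constant $c>1$ such that, as $L\to\infty$,
\begin{equation}\label{known}
I\Big(L,\frac{c}{\log\log L}\Big)\to1\qquad\text{and}\qquad I\Big(L,\frac1{c\log\log L}\Big)\to0 .
\end{equation}
For the standard model this is due to Schonmann \cite{s} and Cerf and Cirillo \cite{cc}. For the modified model it follows from the sharp threshold of Holroyd \cite[Theorem 1]{h}. The sharp threshold for the standard model was found by Balogh, Bollob\'as and Morris \cite{bbm}, and extended to all dimensions in \cite{bbdm}. Of these results we use only \eqref{known}.

The proofs of these thresholds bound $I(L)$ from below by counting internally spanned cubes, and from above by counting large connected sets that fill themselves. The two counts are shown to agree only after taking logarithms twice. This leaves room, at criticality, for a great many large connected sets that contain no large cube, and that might fill the system by cooperating over long distances. With threshold two the difficulty does not arise, since the components of a closed set are then boxes \cite{al}. In two dimensions much finer locality statements are known: see Hartarsky and Teixeira \cite{ht}, and \cite{mod} for the modified model.

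Upper bounds on the width of the critical window go back to Balogh and Bollob\'as \cite{bb}. For the present models, the only earlier lower bound that we know is $L^{-3/2-o(1)}$, which comes from the general bound for increasing events on $L^3$ sites. We have not tried to optimize the exponents $500$ and $501$.

\subsubsection*{Proof outline}

The layer of sites next to a full box evolves at least as fast as a two-dimensional model with threshold two \cite{s}. Hence a full cube of side $R\approx\exp(p^{-2})$ is almost certain to keep growing. This gives one half of Theorem \ref{local}.

For the other half we must show that a very large component of the final set is accompanied by such a cube. We make no attempt to describe the component. Instead we insert a small full cube around one of its sites, and take a maximal full box $Q$ containing the insertion. If $Q$ has stopped growing, then each of its faces meets the final set only in small rectangles. Away from the edges of $Q$, these rectangles are controlled by a two-dimensional process, as in the slicing method of Cerf and Cirillo \cite{cc} (see \cite{h} for the modified model). Near the edges we have no such control. However, the edges are lines, and along any line there are frequent places, which we call gates, where the occupied sites prevent anything but a thin thread from passing. It follows that the original component could not have reached the middle of $Q$. So $Q$ grows to side $R$ (Lemma \ref{insert}).

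The insertion has a cost in probability, but a long component offers many chances to make it. A local modification argument, applied in one slab after another, shows that a long component is extremely unlikely to miss them all (Theorem \ref{key}). Once $\cE_L$ is known to be essentially a union of independent rare events, noise sensitivity follows from hypercontractivity.

\subsubsection*{Notation and conventions}

Distances and diameters refer to the $\ell^\infty$ norm, and $B(x,r)$ is the set of sites within distance $r$ of $x$. Connectivity refers to the nearest-neighbour graph. Boxes, rectangles and segments are parallel to the axes, and their side lengths count sites. A segment is {\bf vacant} if it has no occupied site. We always assume that $p$ is sufficiently small, and we use the scales
$$M:=\lceil p^{-4}\rceil,\qquad k:=\lceil p^{-100}\rceil,\qquad R:=\lceil\exp(p^{-2})\rceil,\qquad N:=\lceil\exp(p^{-400})\rceil,$$
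together with $n:=4N+1$ and $\eta:=\exp(-R^{1/5})$.

A site outside a box has at most one neighbour in it, so boxes are closed. If $W$ is finite, the sites of $\cl W$ can be {\bf listed} so that each site not in $W$ has three earlier neighbours, which in the modified model lie along different axes. Consequently
\begin{equation}\label{comp}
X\subseteq\cl{W\cap X}\quad\text{for every component $X$ of an initial part of the list.}
\end{equation}
Finally we use the doubling observation of Aizenman and Lebowitz \cite{al}: if sites are added to a set one at a time, starting from the empty set, and $s$ is a positive integer, then the first component to attain diameter at least $s$ has diameter at most $2s$.

\section{Lower Bound}

The arguments of this section are standard \cite{al,s}, but we need them in a particular form. The {\bf faces} of a box $Q$ are the six rectangles formed by the sites outside $Q$ that have a neighbour in $Q$.

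Identify each two-dimensional square of side $s$ with $\{1,\ldots,s\}^2$ in some fixed way. Call it {\bf seeded} if $(1,1)$ is occupied and, for $1\le i<s$, neither $\{i+1\}\times[1,i]$ nor $[1,i]\times\{i+1\}$ is vacant. Since $\int_0^\infty-\log(1-e^{-z})\,dz=\pi^2/6$, a square of any size is seeded with probability at least
\begin{equation}\label{seed}
p\prod_{i\ge1}(1-e^{-pi})^2\ge p\,e^{-\pi^2/(3p)}\ge e^{-4/p}.
\end{equation}

\begin{lemma}\label{face}
Let $D$ be a closed set containing a box $Q$ and all the occupied sites of a face $F$ of $Q$.
\begin{enumerate}
\item The components of $D\cap F$ are rectangles, and $D$ contains every seeded square in $F$.
\item Suppose that both sides of $F$ are at least $s$, and that $F$ has no vacant segment of length $s$. Then either $F\subseteq D$, or every component of $D\cap F$ has both sides less than $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
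Consider two segments of $F$ that lie side by side. If $D$ contains the first and one site of the second, then it contains the second, because each successive site has one neighbour in $Q$ and one in each segment. Thus no site of $D\cap F$ is adjacent to a maximal rectangle in $D\cap F$ from outside, and a seeded square is filled one row or column at a time. This proves (i).

In (ii), a component with a side of length at least $s$ must extend right across $F$ in the perpendicular direction, since otherwise an occupied site of $F$ would be adjacent to it from outside. Then its other side is at least $s$ too, and so it equals $F$.
\end{proof}

\begin{lemma}\label{grow}
For any cube $\Lambda$ and any cube $Q\subseteq\Lambda$ of side $R$,
$$\prob\big(Q\subseteq\cl{A\cap\Lambda}\ne\Lambda\big)\le\exp(-R^{1/4}).$$
\end{lemma}

\begin{proof}
Fix a way of enlarging $Q$ to $\Lambda$ by adding one face at a time, taking the three directions cyclically. The passage from side $j$ to side $j+1$ uses three faces, whose sides are $j$ or $j+1$. Let $s=\lceil\sqrt j\,\rceil$. By Lemma \ref{face}, such a face is filled in its turn provided it has no vacant segment of length $s$ and contains a seeded square of side $s$. By \eqref{seed}, and since $j\ge R$, this condition fails with probability at most
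$$2(j+1)^2e^{-ps}+\big(1-e^{-4/p}\big)^{\lfloor j/s\rfloor^2}\le\exp(-j^{1/3}).$$
Now sum over the three faces and over $j\ge R$.
\end{proof}

In particular, for cubes $\Lambda'\subseteq\Lambda$ of sides at least $R$,
\begin{equation}\label{up}
\prob\big(\Lambda'\text{ is internally spanned but $\Lambda$ is not}\big)\le\eta .
\end{equation}

\section{Upper Bound}

The following result says that a large component does not occur without an internally spanned cube. We first deduce Theorem \ref{local} from it.

\begin{thm}\label{key}
Let $\Lambda\subset\Lambda^+$ be concentric cubes of sides $2N+1$ and $n$. The probability that $\cl{A\cap\Lambda}$ has a component of diameter at least $N$, while $\Lambda^+$ is not internally spanned, is at most $\eta$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{local}]
Put $a=I(n)$ and $q=I(\ell)$. To begin with let $L\ge10n$ be arbitrary. On $\cT_L$, list the sites of the torus and take the first component of diameter at least $N$. It lies in a cube of side $2N+1$, and satisfies \eqref{comp}. Theorem \ref{key} therefore gives
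\begin{equation}\label{down}
\prob\big(\cT_L,\text{ and no cube of side $n$ in the torus is internally spanned}\big)\le L^3\eta .
\end{equation}
From \eqref{up} and \eqref{down},
\begin{equation}\label{sandwich}
1-(1-a)^{\lfloor L/n\rfloor^3}-L^3\eta\le I(L)\le L^3(a+\eta).
\end{equation}
Let $L_+=\lceil\exp\exp(c/p)\rceil$ and $L_-=\lfloor\exp\exp(1/(cp))\rfloor$. By \eqref{known} we have $I(L_+)\to1$ and $I(L_-)\to0$ as $p\to0$. Moreover $\eta$ is eventually smaller than any fixed power of $1/L_+$. Hence \eqref{sandwich} gives $L_+^{-3}/3\le a\le L_-^{-2}$, and so
$$\eta\le a^{10}\qquad\text{and}\qquad a\le\ell^{-10}.$$
Applying \eqref{sandwich} with $L=\ell$ now yields
\begin{equation}\label{q}
a\le\tfrac12(\ell/n)^3a\le q\le2\ell^3a\le\ell^{-6}.
\end{equation}

Now let $L\ge\ell^2$. Write $\cB=\cB_{L,\ell}$ and $b=\lfloor L/\ell\rfloor^3$, so that $L^3\le2b\ell^3$. Since $\cC_L\subseteq\cT_L$, the probability to be bounded is at most
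$$\Delta:=\prob(\cB\setminus\cC_L)+\prob(\cT_L\setminus\cB).$$
The first term is at most $b\eta$, by \eqref{up}. For the second, note that at most $3L^2(nL/\ell+\ell)\le6L^3n/\ell$ cubes of side $n$ in the torus fail to lie inside a block. Apply \eqref{down}, and then apply \eqref{up} to each cube of side $n$ that does lie inside a block. With \eqref{q} this gives
$$\Delta\le b\eta+2L^3\eta+\frac{6L^3n}{\ell}\,a\le\frac{bq}{\ell}+\frac{24n^4}{\ell}\,bq\le\ell^{-1/2}\,bq .$$
As $\prob(\cB)=1-(1-q)^b\ge\frac12\min\{bq,1\}$, the theorem follows when $bq\le\ell^{1/4}$.

If $bq>\ell^{1/4}$, consider just $b'=\lceil\ell^{1/4}/q\rceil$ of the blocks. The probability that none of them is internally spanned is at most $\exp(-\ell^{1/4})$. So by \eqref{up},
$$\Delta\le\prob(\cC_L^c)+\prob(\cB^c)\le2\exp(-\ell^{1/4})+b'\eta\le\ell^{-1/4},$$
and this suffices because $\prob(\cB)\ge\frac12$.
\end{proof}

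The geometric input to Theorem \ref{key} is the next lemma, whose proof comes at the end of the section. Write $U(x):=B(x,10k)$.

\begin{lemma}\label{insert}
For each site $x$ there is an event, ``$x$ is {\bf good}'', which is determined by $A\cap B(x,2R)$, has probability at least $1-\exp(-p^{-3}/2)$, and has the following property. If $x$ is good, $A'\subseteq A$ is finite, and $x$ lies in a component of $\cl{A'}$ of diameter at least $2k$, then
$$\big\langle A'\cup(A\cap B(x,2R))\cup U(x)\big\rangle$$
contains a cube of side $R$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{key}]
Put $h=R^2$ and $t=R^3$. Call a set {\bf regular} if each of its connected subsets of diameter at least $h$ contains a good site.

\medskip\noindent{\em Step 1: $\Lambda$ is regular with probability at least $1-e^{-R}$.}
If it is not regular, it contains a path of sites that are not good, whose ends are at distance at least $h$. Let $x_1$ be the first site of the path, and let $x_{i+1}$ be the site following the last visit to $B(x_i,4R)$. This defines at least $r=\lfloor R/5\rfloor$ sites. Consecutive ones are at distance $4R+1$, and the balls $B(x_i,2R)$ are disjoint. So the probability in question is at most
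$$|\Lambda|\,\big[(9R)^3\exp(-p^{-3}/2)\big]^r\le e^{-R}.$$

\medskip\noindent{\em Step 2: a crossing of a slab can be seen from one side.}
For $j\in\Z$ let $c_j=j(8t+1)$, and define
$$S_j=\{y\in\Lambda^+:|y_1-c_j|\le4t\},\qquad Y_j=\{y\in\Lambda:|y_1-c_j|\le3t\}.$$
The slabs $S_j$ partition $\Lambda^+$, and $B(x,2R)\subseteq S_j$ for every $x\in Y_j$. Write $S_{\le j}$ and $S_{\ge j}$ for the corresponding unions of slabs, and put
$$C_j=\cl{A\cap\Lambda\cap S_{\le j}},\qquad C'_j=\cl{A\cap\Lambda\cap S_{\ge j}}.$$
Let $E_j$ be the event that $C_j\cap\{|y_1-c_j|\le t\}$ has a connected subset of diameter at least $h$. Define $E_j'$ in the same way from $C_j'$.

We claim that if $\cl{A\cap\Lambda}$ contains a path from $\{y_1=c_j-t\}$ to $\{y_1=c_j\}$, then $E_j$ or $E'_j$ occurs. Suppose that neither does. A component of $C_j$ that meets the two planes $y_1\in\{c_j,c_j+1\}$ then lies in $S_j$, so by \eqref{comp} it is contained in $C'_j$. The same holds with $C_j$ and $C'_j$ exchanged, so these sets agree on the two planes. Hence
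$$\big(C_j\cap\{y_1\le c_j\}\big)\cup\big(C'_j\cap\{y_1>c_j\}\big)$$
agrees with $C_j$ on $\{y_1\le c_j+1\}$ and with $C'_j$ on $\{y_1\ge c_j\}$. It is therefore closed, and it contains $A\cap\Lambda$. So it contains the path, and $E_j$ occurs after all.

\medskip\noindent{\em Step 3: each such slab gives a chance of a cube.}
Let $G_j$ be the increasing event that $\cl{A\cap S_{\le j}}$ contains a cube of side $R$, and let
$$\cN_j=\big(E_j\cap\{Y_j\text{ is regular}\}\big)\setminus G_j .$$
Both events are determined by $A\cap S_{\le j}$. Fix any value of $A\cap S_{\le j-1}$, regard them as sets of configurations $\omega=A\cap S_j$, and let $\prob'$ be the law of $\omega$. We claim that
\begin{equation}\label{trial}
\prob'(G_j)\ge\gamma\,\prob'(\cN_j),\qquad\text{where }\gamma:=\exp(-p^{-301}).
\end{equation}
The proof is by local modification in the manner of \cite{ag}, with a multi-valued map as in \cite{dst}. It is essential that no factor of the volume of the slab is lost.

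Let $V(\omega)$ be the set of good sites of $Y_j$ that lie in a component of $C_j$ of diameter at least $h$. By Lemma \ref{insert},
\begin{equation}\label{mod}
x\in V(\omega)\quad\Longrightarrow\quad\omega\cup U(x)\in G_j .
\end{equation}
Give each site $x$ the weight $\mu(x)=2^{-|x_1-c_j|/h}$. If $\omega\in\cN_j$, then the connected set in the definition of $E_j$ contains a site of $V(\omega)$, so $\mu(V(\omega))\ge2^{-R}$. For $\omega'\in G_j$ let
$$J(\omega')=\big\{x:\ \omega'=\omega\cup U(x)\text{ for some $\omega\in\cN_j$ with }x\in V(\omega)\big\}.$$
We show that whenever $\omega\in\cN_j$, $x\in V(\omega)$ and $\omega'=\omega\cup U(x)$,
\begin{equation}\label{pre}
\mu(J(\omega'))\le R^7\mu(V(\omega)).
\end{equation}

Let $X$ be the component of $x$ in $C_j$, in the configuration $\omega$. Let $x'\in J(\omega')$, say $\omega'=\tilde\omega\cup U(x')$ with $\tilde\omega\in\cN_j$. If $\|x-x'\|>3R$, then $U(x')$ must meet $X$. Indeed, if it does not, then emptying $U(x')$ affects neither the goodness of $x$ nor, by \eqref{comp}, the component $X$. Thus $x\in V(\omega\setminus U(x'))$, and \eqref{mod} gives $\omega'\setminus U(x')\in G_j$. But $\omega'\setminus U(x')\subseteq\tilde\omega$ and $\tilde\omega\notin G_j$, a contradiction.

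Every site of $X$ has, within distance $h$, a connected subset of $X$ of diameter at least $h$. Since $Y_j$ is regular, it follows that each $x'\in J(\omega')$ with $|x'_1-c_j|\le2t$ is within distance $2h$ of $V(\omega)$. (If $\|x-x'\|\le3R$ this is immediate.) These sites $x'$ have total weight at most $4(4h+1)^3\mu(V(\omega))$. The other sites of $J(\omega')$ have total weight at most $|\Lambda|2^{-2R}\le2^{-R}\le\mu(V(\omega))$. This proves \eqref{pre}.

Given $\omega'$ and $x\in J(\omega')$, the configurations $\omega$ with $\omega\cup U(x)=\omega'$ have total probability $p^{-(20k+1)^3}\prob'(\omega')$. Therefore
\begin{align*}
\prob'(\cN_j)&=\sum_{\omega\in\cN_j}\ \sum_{x\in V(\omega)}\frac{\mu(x)}{\mu(V(\omega))}\,\prob'(\omega)\\
&\le R^7p^{-(20k+1)^3}\sum_{\omega'\in G_j}\ \sum_{x\in J(\omega')}\frac{\mu(x)}{\mu(J(\omega'))}\,\prob'(\omega')
\ \le\ \gamma^{-1}\prob'(G_j),
\end{align*}
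which is \eqref{trial}.

\medskip\noindent{\em Step 4: conclusion.}
Since $G_{j-1}\subseteq G_j$, the variables
$$W_j={\bf1}_{G_j^c}\prod_{i\le j}\big(1+\gamma{\bf1}_{\cN_i}\big)$$
satisfy $W_j=W_{j-1}(1-{\bf1}_{G_j}+\gamma{\bf1}_{\cN_j})$. By \eqref{trial} they form a supermartingale, which starts at $1$. So the probability that at least $N/(20t)$ of the events $\cN_j$ occur, while $\cl{A\cap\Lambda^+}$ contains no cube of side $R$, is at most
$$(1+\gamma)^{-N/(20t)}\le e^{-R}.$$

Suppose that a component of $\cl{A\cap\Lambda}$ extends a distance $N$ along the first axis. Then Step 2 applies for at least $N/(10t)$ values of $j$. So at least $N/(20t)$ of the events $E_j$ occur, or the same is true of the $E'_j$. There are six symmetric cases, allowing for the choice of axis. With Step 1, we see that the probability that $\cl{A\cap\Lambda}$ has a component of diameter at least $N$, while $\cl{A\cap\Lambda^+}$ has no cube of side $R$, is at most $7e^{-R}$. By Lemma \ref{grow}, the probability in the theorem is at most $7e^{-R}+n^3\exp(-R^{1/4})\le\eta$.
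\end{proof}

\begin{proof}[Proof of Lemma \ref{insert}]
Put
$$K=300,\qquad w=12(K+2),\qquad m=\lceil5p^{-1}\log(1/p)\rceil .$$
Consider a system of coordinates $(y_1,y_2,y_3)$, with origin at any site and with axes along the lattice directions, in any order and with any signs. Call it a {\bf gate} if the following conditions hold, and also hold with the first two coordinates exchanged.
\begin{itemize}
\item[(G1)] No site of $\{-2,-1\}\times\{1,2\}\times[-m,w+m]$ is occupied.
\item[(G2)] For $3\le u\le M$, neither $\{(-1,u)\}\times[-m,-1]$ nor $\{(-1,u)\}\times[w+1,w+m]$ is vacant.
\item[(G3)] The box $Z=[-6k,6k]^2\times[-2M,2M]$ contains no set of $K+1$ occupied sites of diameter at most $w$.
\end{itemize}
The two versions of (G1) concern $8(2m+w+1)$ sites, so they hold with probability $(1+o(1))p^{80}$. The two versions of (G2) concern other sites, and fail with probability at most $4Me^{-pm}=o(1)$. Condition (G3) fails with probability $O(|Z|p^{K+1})=O(p^{97})$. So a given system is a gate with probability at least $p^{81}$, and this event is determined by $A\cap Z$.

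Declare $x$ to be good if:
\begin{itemize}
\item[(a)] $B(x,2R)$ has no vacant segment of length $M$;
\item[(b)] every $M\times R$ rectangle in $B(x,2R)$ contains a seeded square of side $M$;
\item[(c)] every system of coordinates with origin in $B(x,R)$ becomes a gate when it is translated along its third axis by some $s\in[2M,k-2M]$.
\end{itemize}
In (c), each system has at least $p^{-95}$ translates whose boxes $Z$ are disjoint. Using \eqref{seed}, the probability that $x$ is not good is therefore at most
$$O(R^3)\Big[\exp(-p^{-3})+\exp\big(-e^{-4/p}\lfloor R/M\rfloor\big)+\exp(-p^{-14})\Big]\le\exp(-p^{-3}/2).$$

Now let $x$ and $A'$ be as in the lemma. Put $C=\cl{A'}$, and fix a listing of $C$. Let $D\supseteq C$ be the closed set displayed in the lemma. Choose a box $Q$ that is maximal subject to $U(x)\subseteq Q\subseteq D$ and to having all sides at most $R$. By (a), (b) and Lemma \ref{face}, every face of $Q$ with a side of length $R$ is contained in $D$. Hence if one side of $Q$ equals $R$ then all three do, and we are done.

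Suppose then that all sides of $Q$ are less than $R$. We shall reach a contradiction. No face of $Q$ is contained in $D$, so Lemma \ref{face} shows that
\begin{equation}\label{stuck}
\text{for each face $F$, the components of $D\cap F$ are rectangles with sides $<M$.}
\end{equation}

\medskip\noindent{\em Step 1: a two-dimensional bound on the faces.}
Let $F$ be a face, and let $\partial F$ be the set of its sites with fewer than four neighbours in $F$. Let $\Gamma$ be a component of $D\cap F$, and let $\Gamma'$ be its translate by one step away from $Q$. Write $\pi$ for the orthogonal projection onto the plane of $F$, and $[\,\cdot\,]$ for closure in that plane under the rule that adds any site with two neighbours in the set. We claim that
\begin{equation}\label{slice}
C\cap\Gamma\subseteq P:=\Big[\pi\big(A\cap(\Gamma\cup\Gamma')\big)\cup(\Gamma\cap\partial F)\Big].
\end{equation}
Call two neighbours {\bf lateral} if the step between them is parallel to $F$.

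In the modified model, consider the first site of $C\cap\Gamma$ outside $P$. It is unoccupied and not in $\partial F$, so it has two earlier neighbours in $F$. These lie in $\Gamma$, and hence in $P$, a contradiction.

In the standard model, let $y$ be the first site of $C\cap(\Gamma\cup\Gamma')$ with $\pi(y)\notin P$. Again $y$ is unoccupied and $\pi(y)\notin\partial F$. Every lateral neighbour $y'\in D$ of $y$ lies in $\Gamma\cup\Gamma'$. This is clear if $y\in\Gamma$. If $y\in\Gamma'$, then $\pi(y')$ has three neighbours in $D$, namely $y'$, $\pi(y)$ and a site of $Q$, and so $\pi(y')\in\Gamma$. Of the two non-lateral neighbours of $y$, one lies in $\Gamma\cup\Gamma'$ and has the same projection as $y$, so it is not an earlier site of $C$. Hence $y$ has two earlier lateral neighbours. Their projections lie in $P$, so $\pi(y)\in P$, a contradiction. This proves \eqref{slice}.

\medskip\noindent{\em Step 2: choosing a gate.}
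An {\bf edge} of $Q$ is one of the twelve lines of sites in $Q$ on which two coordinates take extreme values. Let $T$ be the set of sites of $Q$ within distance $1$ of an edge. By hypothesis, $C$ contains a path from $x$ to distance $k$ inside $B(x,k)\subseteq Q\setminus T$. Add the sites of $C\cap(Q\setminus T)$ in their listed order, and let $X$ be the first component of diameter at least $k$. Then $X$ has diameter at most $2k$, and
\begin{equation}\label{earlier}
\text{every earlier neighbour in $Q\setminus T$ of a site of $X$ belongs to $X$.}
\end{equation}

Choose a direction in which $X$ extends a distance at least $k$, and a site $z\in X$. If some edge of $Q$ in this direction passes within distance $3k$ of $z$, take it as the third axis, and orient the other axes so that $Q\subseteq\{y_1\ge0,\ y_2\ge0\}$. We call this the {\bf edge case}. Otherwise, let the third axis be the line through $z$ in the chosen direction. In both cases $X$ is within distance $5k$ of the axis. Since the sides of $Q$ exceed $20k$, every edge parallel to the axis, other than the axis itself, is at distance more than $k$ from $X$.

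By (c), we can place the origin on the axis so that the coordinates form a gate, and so that $y_3$ takes every value in $[-2M,2M]$ on $X$. The edges of $Q$ perpendicular to the axis then lie in $\{|y_3|\ge2M\}$. Let
$$\Sigma=\{y:0\le y_3\le w\}.$$
The connected set $X$ crosses the slab $\Sigma$, and $X\cap\Sigma\subseteq Z$. We show that this is impossible.

Start with the cubes $B(y,2)$, where $y$ runs over $A\cap Z$ and the two sites $(0,0,0)$ and $(0,0,w)$. As long as two of the boxes are within distance $2$ of each other, replace them by the smallest box containing both. A box formed from $j$ of the original cubes has diameter at most $6j-2$. The first box with $j>K+2$ would have $j\le2(K+2)$, and so would violate (G3). Hence the final boxes have diameters less than $w$, and they are at distance at least $3$ from each other. Let $H$ be their union. Then
\begin{equation}\label{one}
\text{a site outside $H$ has at most one neighbour in $H$.}
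\end{equation}

\medskip\noindent{\em Step 3: if $v\in C\setminus Q$ has a neighbour in $X\cap\Sigma$, then $v\in H$.}
Such a site $v$ lies in $\Sigma$, in a face $F$ parallel to the axis. Let $\Gamma$ be its component in $D\cap F$. By \eqref{stuck} we have $\Gamma\cup\Gamma'\subseteq Z$, so $H$ contains the projections of the occupied sites of $\Gamma\cup\Gamma'$. If $\Gamma$ does not meet $\partial F$, then \eqref{slice} and \eqref{one} give $v\in H$.

Suppose that $\Gamma$ meets $\partial F$. By \eqref{stuck} and the positions of the edges found in Step 2, we are in the edge case, and $\Gamma$ meets $\partial F$ only next to the axis. Exchanging the first two coordinates if necessary, we have
$$\Gamma=\{-1\}\times[0,u]\times\Theta\qquad\text{and}\qquad\Gamma\cap\partial F\subseteq\{y_2=0\},$$
where $u<M$ and $\Theta$ is an interval meeting $[0,w]$. The neighbour of $v$ in $Q$ is not in $T$, so $u\ge v_2\ge2$.

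The interval $\Theta$ contains neither $[-m,-1]$ nor $[w+1,w+m]$, for otherwise (G2) would give an occupied site of $F$ adjacent to $\Gamma$ in the row $y_2=u+1$. Thus $\Theta\subseteq[-m,w+m]$. By (G1), every occupied site of $\Gamma\cup\Gamma'$ has $y_2=0$ or $y_2\ge3$. In the plane of $F$, the set
$$\{y_2=0\}\cup\big(H\cap\{y_2\ge3\}\big)$$
is closed under the two-neighbour rule, by \eqref{one}. So it contains the set $P$ of \eqref{slice}, and hence $v$. Since $v_2\ne0$, we conclude that $v\in H$.

\medskip\noindent{\em Step 4: $X\cap\Sigma\subseteq H$.}
If not, let $y$ be the first site of $X\cap\Sigma$ outside $H$. It is unoccupied, so it has three earlier neighbours in $C$. Each of them lies outside $\Sigma$, or in $T\cap\Sigma$, or in $H$. Indeed, an earlier neighbour in $\Sigma\setminus Q$ is in $H$ by Step 3, and one in $\Sigma\cap Q\setminus T$ is in $H$ by \eqref{earlier} and the choice of $y$.

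At most one neighbour of $y$ lies in $H$, by \eqref{one}. At most one lies outside $\Sigma$, and then $y_3\in\{0,w\}$. At most one lies in $T\cap\Sigma$, and then we are in the edge case and this neighbour is in the box $\{0,1\}^2\times[0,w]$. All three possibilities must therefore occur. But the last two together place $y$ within distance $2$ of $(0,0,0)$ or $(0,0,w)$, and so in $H$. This proves Step 4.

\medskip
Since $X$ crosses $\Sigma$, the set $X\cap\Sigma$ contains a path of diameter at least $w$. The components of $H$ have diameter less than $w$, so we have the required contradiction.
\end{proof}

\section{Noise Sensitivity}

We use hypercontractivity in the following form. Let $p<1/2$, and let $(P_s)$ be the semigroup that resamples each of finitely many Bernoulli$(p)$ variables at rate $1$. Then for every function $f$ and every $s\ge0$,
$$\|P_sf\|_2\le\|f\|_{1+e^{-4\alpha s}},\qquad\text{where }\alpha=\frac{1-2p}{\log((1-p)/p)}.$$
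For one variable this follows by duality from Theorems 3.5 and A.2 of Diaconis and Saloff-Coste \cite{dsc}, and the inequality tensorizes. Take $f$ to be the indicator of an event $E$, and define $\tau\ge\epsilon$ by $1-e^{-\tau}=\epsilon$. We obtain
\begin{equation}\label{hyper}
\prob(A\in E,\ A^\epsilon\in E)=\|P_{\tau/2}f\|_2^2\le\prob(E)^{2/(1+e^{-2\alpha\tau})}\le\prob(E)^{1+\tanh(\alpha\epsilon)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{noise}]
Theorem \ref{local} applies at both densities in \eqref{known}, so the limits there hold for $\cT_L$ as well as for $\cC_L$. By monotonicity, for large $L$,
\begin{equation}\label{range}
\frac1{c\log\log L}\le p\le\frac c{\log\log L}.
\end{equation}
Let $\ell=\lceil\exp(p^{-500})\rceil$, $q=I(\ell,p)$, $b=\lfloor L/\ell\rfloor^3$ and $\cB=\cB_{L,\ell}$. Then $\log\ell=O((\log\log L)^{500})$, and Theorem \ref{local} gives $\prob(\cE_L\triangle\cB)\to0$. So it suffices to prove both statements for $\cB$. Since $\prob(\cB)=1-(1-q)^b$ stays away from $0$ and $1$, the product $bq$ stays away from $0$ and $\infty$. In particular $\log(1/q)\sim3\log L$.

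(i) Let $q_2$ be the probability that a given block is internally spanned in both $A$ and $A^\epsilon$. By \eqref{range} we have $\alpha\sim1/\log\log\log L$, so \eqref{hyper} gives
$$q_2/q\le\exp\big(-\tanh(\alpha\epsilon)\log(1/q)\big)\to0 .$$
The blocks are disjoint, and therefore
$$\prob(A\notin\cB,\ A^\epsilon\notin\cB)=(1-2q+q_2)^b=e^{-2bq}+o(1)=\prob(\cB^c)^2+o(1).$$

(ii) If $A\in\cB$ and $A^\epsilon\notin\cB$, then some site was resampled in the first block that is internally spanned in $A$. This has probability at most $\ell^3\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{law}]
Define $\ell$, $q$ and $b$ as in the last proof.

(i) By \eqref{q} we have $q\to0$, so $-b\log(1-q)=(1+o(1))\rho L^3$ uniformly in $L\ge\ell^2$. Hence $\prob(\cB_{L,\ell})=(1+o(1))(1-e^{-\rho L^3})$, and Theorem \ref{local} gives the result.

(ii) Both $p$ and $p'$ satisfy \eqref{range}, so the same $\ell$ is admissible in Theorem \ref{local} at both densities. Put $q'=I(\ell,p')$. Then $bq\to-\log(1-\delta)$ and $bq'\to-\log\delta$, so $q'/q$ tends to a limit greater than $1$. On the other hand $q'\le(p'/p)^{\ell^3}q$, since this inequality holds for the probability of each configuration in a block. Thus $p'-p$ is at least a positive constant times $p\ell^{-3}$, which exceeds $\exp(-(\log\log L)^{501})$ for large $L$.
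\end{proof}

\section*{Open Problems}

\begin{enumerate}
\item Prove the conjecture of Bartha and Pete for $d\ge4$. Our argument needs two new ingredients there. Two faces of a box meet along a set of dimension at least two, so a gate can be bypassed. Also, for thresholds $r\ge4$, a long connected set in a face need not cause that face to fill.
\item Does Theorem \ref{local} hold, with some error term tending to $0$, for blocks whose side is a power of $\log L$ at criticality?
\item Find the order of $\epsilon$ at which the correlation in Theorem \ref{noise} passes from $1$ to $0$. Is it $(\log L)^{-1+o(1)}$?
\end{enumerate}

\end{document}
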